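\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\rad}{\operatorname{rad}}

\begin{document}

\title{On Lattices over Ramified Regular Local Rings and Gersten's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $A$ be a regular local ring with field of fractions $\mathbb{K}$. Gersten's
conjecture \cite{G}, and its analogues for Witt rings and Milnor $K$-groups,
begin with two predictions. A class over $A$ which vanishes over $\mathbb{K}$
should vanish (\emph{injectivity}), and a class over $\mathbb{K}$ which is
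unramified at every prime of height 1 should come from $A$ (\emph{purity}). For
the Witt ring $W(A)$ of symmetric bilinear forms, the injectivity question goes
back to \cite{CRW} and \cite{Kn}. When 2 is invertible, both predictions hold in
dimension at most 4 (see \cite{BW}), for rings containing a field (see
\cite{BGPW}), and for unramified rings (see \cite{J}). For Milnor $K$-groups they
are proved in \cite{Ke} for rings containing an infinite field.

We show that in mixed characteristic both predictions are false, for the Witt
ring and for the Milnor $K$-groups. The simplest example is the lattice with Gram
matrix
\[\begin{pmatrix} axy & 1 \\ 1 & xy \end{pmatrix}\quad\text{over}\quad
A=\mathbb{Z}[a,x,y]_{(2,x,y)}/(x^{2}+ay^{2}-2),\]
which is hyperbolic over $\mathbb{K}$ and non-zero in $W(A)$. We then determine
the kernel of $W(A) \to W(\mathbb{K})$ for \emph{every} regular local ring of
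dimension 2 and mixed characteristic $(0,2)$. In particular, this map is
injective if and only if some component of the divisor $2=0$ meets some curve
with odd multiplicity. For each prime $p$ and each $n\geq3$ we also write down a
non-zero symbol in $K_{n}^{M}(A)$ which vanishes over $\mathbb{K}$, with $A$ of
dimension 2 and residue characteristic $p$. Purity fails, in both theories, in
dimension 3.

The rank 2 lattices we use come from Zemel's study \cite{Z} of lattices over valuation rings. In
residue characteristic 2 the Jordan decomposition involves rank 2 lattices
$M_{\alpha,\beta}$, and Sections 3 and 4 of \cite{Z} describe them by two kinds
of data. One is the generalized Arf invariant, obtained from the product
$\alpha\beta$ by disregarding elements of the form $2t-t^{2}$. The other is given
by the norms of vectors modulo 2. Over a valuation ring, a lattice for which the
first is trivial has Witt class 0, whatever the second may be. We use the same
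lattices over rings of dimension 2. There one can have
$\alpha\beta=2t-t^{2}$ while the norms modulo 2 still detect the Witt class.

Some other ingredients are classical. The invariant of Lemma \ref{tau} is, for
fields, the one used in \cite{Ka}. Skew-symmetric forms on modules of finite
length appear as obstructions in \cite{O} and \cite{P}, where they cause no harm
because 2 is invertible. For Quillen's $K$-theory, Feld \cite{F} has given a
ramified ring of dimension 2 for which injectivity fails for $K_{2}$ with
coefficients in $\mathbb{Z}/3$. That example, which we quote from memory,
suggested looking at rings of the present shape. Our symbols are non-zero in
Quillen's integral groups as well. However, we recall announcements of integral
counterexamples for those groups, and claim no priority for the bare failure in
that theory. We know of no earlier counterexample for Witt rings or for Milnor
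$K$-groups. Our results do not affect the conjecture for Witt rings when 2 is
invertible, nor its version for quadratic forms, nor the $K$-theory of discrete
valuation rings.

Section \ref{Rank2} presents the rank 2 counterexample. Section \ref{Link}
attaches a form on a module of finite length to a lattice which is hyperbolic
over $\mathbb{K}$, and Section \ref{Kernel} uses it to compute the kernel in
dimension 2. Section \ref{Symbols} translates the example into symbols, in every
residue characteristic. The failure of purity is proved in Section \ref{Purity}.

\section{Rank 2 Lattices with Square Discriminant \label{Rank2}}

Let $A$ be a commutative local ring with maximal ideal $\m$ and residue field
$k$. By a \emph{lattice} we always mean a unimodular one, namely a free module
$V$ of finite rank with a symmetric bilinear form $(\cdot,\cdot)$ whose Gram
matrix is invertible. We write $v^{2}$ for the \emph{norm} $(v,v)$, and $V(u)$
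for $V$ with the form multiplied by $u$. A lattice is \emph{metabolic} if it has
a direct summand $L$ with $L=L^{\perp}$. Equivalently, it has a Gram matrix of
the form $\left(\begin{smallmatrix}0&I\\I&C\end{smallmatrix}\right)$. Two
lattices have the same class in the \emph{Witt ring} $W(A)$ if they become
isomorphic after adding metabolic lattices to them. Over a field, every Witt
class has a unique anisotropic representative, and a space of class 0 is
metabolic. For all this see Chapters I and III of \cite{MH}.

Following \cite{Z}, we let $M_{\alpha,\beta}$ be $A^{2}$ with the Gram matrix
$\left(\begin{smallmatrix}\alpha&1\\1&\beta\end{smallmatrix}\right)$. It is a
lattice whenever $\alpha\beta\in\m$.

\begin{lem}
Let $f,g\in\m$ and $f',g' \in A$ satisfy $fg'+gf'=2$, and put $\alpha=ff'$ and
$\beta=gg'$. Then the vector $w=(g,-f)$ of $M_{\alpha,\beta}$ has norm 0, and its
pairings with the elements of $M_{\alpha,\beta}$ form the ideal $fA+gA$.
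\label{factor}
\end{lem}

\begin{proof}
The norm of the vector with coordinates $s$ and $t$ is
\[\alpha s^{2}+2st+\beta t^{2}=(fs+gt)(f's+g't),\]
which vanishes at $w$. The pairings of $w$ with the two basis vectors are
$f(gf'-1)$ and $g(1-fg')$, and both factors in parentheses are units.
\end{proof}

Note that here $\alpha\beta=2t-t^{2}$ for $t=gf'$, so the generalized Arf
invariant is trivial. Over a valuation ring, $w$ is a multiple of a primitive
vector and the lattice is metabolic. More generally, if $A$ is a valuation ring
then $V$ meets every subspace of $V\otimes\mathbb{K}$ in a direct summand, so
that $W(A) \to W(\mathbb{K})$ is injective. To see that other rings behave
differently we need an invariant built from the norms modulo 2.

\begin{lem}
Let $R$ be a local ring of characteristic 2, let $R^{(2)}$ be its subring of
squares, and put $T(R)=R\otimes_{R^{(2)}}R$. For a lattice $V$ with Gram matrix
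$G$ define
\[\tau(V)=\sum_{i}G_{ii}\otimes(G^{-1})_{ii}.\]
Then $\tau$ induces an additive map $W(R) \to T(R)$, which is functorial in $R$.
\label{tau}
\end{lem}

\begin{proof}
Let $G'=P^{t}GP$ with $P$ invertible. As $2=0$, we have
\[G'_{ii}=\sum_{j}P_{ji}^{2}G_{jj},\qquad
(G'^{-1})_{ii}=\sum_{l}(P^{-1})_{il}^{2}(G^{-1})_{ll}.\]
Squares pass through the tensor product, and
$\sum_{i}P_{ji}^{2}(P^{-1})_{il}^{2}$ is the square of the $jl$-entry of the
identity matrix. Hence $\tau(V)$ does not depend on the basis. It is clearly
additive and functorial. Finally, the inverse of
$\left(\begin{smallmatrix}0&I\\I&C\end{smallmatrix}\right)$ is
$\left(\begin{smallmatrix}-C&I\\I&0\end{smallmatrix}\right)$, so for a metabolic
lattice every term in the sum vanishes.
\end{proof}

For a unit $u$ and $\Delta=1+\alpha\beta$, the definition gives
\begin{equation}
\tau\big(M_{\alpha,\beta}(u)\big)=u\alpha\otimes\frac{\beta}{u\Delta}
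+u\beta\otimes\frac{\alpha}{u\Delta}. \label{tauM}
\end{equation}

\begin{thm}
The ring $A=\mathbb{Z}[a,x,y]_{(2,x,y)}/(x^{2}+ay^{2}-2)$ is regular local of
dimension 2. The class of $M_{axy,xy}$ is non-zero in $W(A)$ and vanishes in
$W(\mathbb{K})$. \label{example}
\end{thm}

\begin{proof}
The localized polynomial ring is regular with parameters $2$, $x$, and $y$, and
the relation is congruent to $-2$ modulo the square of its maximal ideal. So $A$
is regular with parameters $x$ and $y$. Lemma \ref{factor} with $f=x$, $g=y$,
$f'=ay$, and $g'=x$ gives a non-zero vector of norm 0, so the lattice is
metabolic over $\mathbb{K}$.

The ring $A$ maps onto $R=\mathbb{F}_{2}(a)[x,y]/(x^{2},y^{2})$, and
$R^{(2)}$ is the field $\mathbb{F}_{2}(a^{2})$. By \eqref{tauM}, the value of
$\tau$ on the reduction of our lattice is $axy \otimes xy+xy \otimes axy$. This
is non-zero, because $xy$ and $axy$ are linearly independent over $R^{(2)}$.
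\end{proof}

The proof uses only the map to $R$. It therefore applies also to the completion
of $A$ and to the power series rings over it, which gives complete
counterexamples in every dimension $d\geq2$.

\section{Linking Modules \label{Link}}

In this section and the next one, $A$ is a regular local ring of dimension 2 with
parameters $x$ and $y$. We assume that $\mathbb{K}$ has characteristic 0 and $k$
has characteristic 2. Subscripts $x$, $y$, and $xy$ on modules denote
localizations, and $\lambda$ denotes length. We use the following standard facts
(see Chapters 1--3 of \cite{BH}). Finitely generated reflexive modules are free,
and so are kernels of maps between free modules of finite rank. We have
$A_{x} \cap A_{y}=A$, and
\[H=A_{xy}/(A_{x}+A_{y})\]
is an injective hull of $k$. We identify its socle with $k$ by means of
$\frac{1}{xy}$. If $N$ has finite length then $\mathrm{Hom}(N,H)$ and
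$\mathrm{Ext}^{2}(N,A)$ have the same length as $N$, and
$\mathrm{Ext}^{i}(N,A)=0$ for $i<2$.

\begin{defn}
A \emph{linking module} is a module $E$ of finite length with a skew-symmetric
bilinear pairing $E \times E \to H$ whose radical is 0.
\end{defn}

For a submodule $N$ of a linking module we have $N^{\perp\perp}=N$ and
$\lambda(N)+\lambda(N^{\perp})=\lambda(E)$. If $P$ is any finitely generated
module with a skew-symmetric pairing into $H$, then $P/\rad P$ is a linking
module. A linking module killed by $\m$ is a non-degenerate \emph{symmetric}
bilinear space over $k$, since $k$ has characteristic 2. The next lemma is the
usual d\'{e}vissage (compare \cite{QSS}).

\begin{lem}
Let $N$ be a maximal totally isotropic submodule of a linking module $E$. Then
$N^{\perp}/N$ is killed by $\m$, and its class $e(E) \in W(k)$ does not depend on
$N$. Moreover:

$(i)$ The rank of $e(E)$ is congruent to $\lambda(E)$ modulo 2, and $e(E)=0$ if
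and only if $E$ has a submodule equal to its orthogonal complement.

$(ii)$ The class $e$ is additive on orthogonal sums, and $e(B \otimes E)=[B
\otimes k] \cdot e(E)$ for every lattice $B$.

$(iii)$ If a map $P \to E$ preserves the pairings and its image $S$ contains
$S^{\perp}$, then $e(E)=e(P/\rad P)$. \label{devis}
\end{lem}

\begin{proof}
The module $E_{0}=N^{\perp}/N$ has no non-zero totally isotropic submodule. If
$\m^{j+1}E_{0}=0$ with $j\geq1$ then $\m^{j}E_{0}$ is totally isotropic, hence 0.
Thus $\m E_{0}=0$.

Let $N'$ be another maximal totally isotropic submodule. The image of $N' \cap
N^{\perp}$ in $E_{0}$ is totally isotropic, so $N' \cap N^{\perp} \subseteq N$.
Taking complements gives $N^{\perp} \subseteq N'^{\perp}+N$, whence $N^{\perp}
\cap N'^{\perp}$ maps onto $E_{0}$. So $E_{0}$ is the quotient of $N^{\perp} \cap
N'^{\perp}$ by its radical, and by symmetry so is $N'^{\perp}/N'$.

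Part $(i)$ holds because $\lambda(E_{0})=\lambda(E)-2\lambda(N)$ and $E_{0}$ is
anisotropic. It also follows that $e(N_{1}^{\perp}/N_{1})=e(E)$ for every totally
isotropic $N_{1}$. This reduces $(ii)$ to spaces over $k$, for which $e$ is the
Witt class. Taking $N_{1}=S^{\perp}$ gives $(iii)$, since
$S/S^{\perp} \cong P/\rad P$.
\end{proof}

Let $V$ be a lattice. An \emph{isotropic submodule} of $V$ is the intersection
$L$ of $V$ with a totally isotropic subspace of $V\otimes\mathbb{K}$. We call $L$
a \emph{generic Lagrangian} if $L=L^{\perp}$. The modules $L$ and $L^{\perp}$ are
the orthogonal complements of each other, hence they are free. At a prime
$\p\neq\m$ they are direct summands of $V_{\p}$, because $A_{\p}$ is a valuation
ring. Therefore the cokernel of the map $V\to(L^{\perp})^{*}$ has finite length,
and every $\xi\in(L^{\perp})^{*}$ is given by pairing with some $\xi_{x} \in
V_{x}$, and also with some $\xi_{y} \in V_{y}$. These \emph{lifts} are unique
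modulo $L_{x}$ and $L_{y}$ respectively, and $\xi_{x}-\xi_{y} \in L_{xy}$. For
$\xi$ and $\eta$ in $(L^{\perp})^{*}$ we put
\begin{equation}
\langle\xi,\eta\rangle=(\xi_{x},\eta_{y})=\eta(\xi_{x}-\xi_{y})\quad\text{in }H.
\label{pairing}
\end{equation}
The two expressions differ by $(\xi_{y},\eta_{y}) \in A_{y}$, and the second one
shows that the value does not depend on the lifts. Expanding the equality
$(\xi_{x}-\xi_{y},\eta_{x}-\eta_{y})=0$ shows that the pairing is skew-symmetric.
We denote the linking module $(L^{\perp})^{*}/\rad$ by $E(V,L)$, and its class in
$W(k)$ by $e(V,L)$. The construction commutes with orthogonal sums and with
tensor products by lattices.

\begin{lem}
If $L$ is a generic Lagrangian then $E(V,L)$ is the cokernel of $V \to L^{*}$.
\label{coker}
\end{lem}

\begin{proof}
By \eqref{pairing}, an element $\xi$ is in the radical precisely when the
coordinates of $\xi_{x}-\xi_{y}$ in a basis of $L$ lie in $A_{x}+A_{y}$. This
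means that the lifts can be chosen to be equal, and then they lie in $V_{x} \cap
V_{y}=V$.
\end{proof}

\begin{prop}
If $V$ has a generic Lagrangian $L$ with $e(V,L)=0$, then $V$ has class 0 in
$W(A)$. \label{surgery}
\end{prop}

\begin{proof}
By Lemma \ref{devis} there is a submodule $N=N^{\perp}$ of $E(V,L)$. Choose a
free module $F$ of finite rank and a map $\xi:F \to L^{*}$ whose image in
$E(V,L)$ is $N$. Choose also linear lifts $\xi_{x}:F \to V_{x}$ and $\xi_{y}:F
\to V_{y}$. Let $L'$ consist of the pairs $(v,f) \in V \oplus F$ for which
$(v,\cdot)+\xi(f)$ vanishes on $L$. It is free, and its rank is the sum of the
ranks of $L$ and $F$. We shall embed it as a Lagrangian direct summand of a
lattice in the class of $V$.

As $N$ is totally isotropic, there are bilinear forms $q_{x}$ and $q_{y}$ on $F$,
with values in $A_{x}$ and $A_{y}$ respectively, such that
\[q_{y}(f,f')-q_{x}(f,f')=\xi(f')(\xi_{x}f-\xi_{y}f).\]
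For $m=(v,f) \in L'$ we have $v+\xi_{x}f \in L_{x}$ and $v+\xi_{y}f \in L_{y}$,
and we define
\[h(m)(f')=\xi(f')(v+\xi_{x}f)+q_{x}(f,f')=\xi(f')(v+\xi_{y}f)+q_{y}(f,f').\]
This value lies in $A_{x} \cap A_{y}=A$, so $h$ maps $L'$ to $F^{*}$. Let
$m'=(v',f')$ be another element of $L'$. Expanding
$(v+\xi_{x}f,v'+\xi_{x}f')=0$ gives
\[(v,v')+h(m)(f')+h(m')(f)=(\xi_{x}f,\xi_{x}f')+q_{x}(f,f')+q_{x}(f',f).\]
Denote the right hand side by $-s(f,f')$. The same identity holds with $y$ in
place of $x$, and the image of $L'$ spans $F\otimes\mathbb{K}$. Hence the
symmetric form $s$ on $F$ takes values in $A$. Endow $F \oplus F^{*}$ with the
metabolic form $s(f,f')+\varphi(f')+\varphi'(f)$, and let $V'$ be its orthogonal
sum with $V$. Then $m\mapsto\big(v,f,h(m)\big)$ embeds $L'$ as a totally
isotropic submodule of $V'$ of half the rank. It suffices to show that $V' \to
L'^{*}$ is surjective, for then $L'$ is a direct summand and $V'$ is metabolic.

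Let $I$ be the kernel of $F \to N$. We have an exact sequence $0 \to L \to L' \to
I \to 0$, whose dual is
\[0 \to F^{*} \to L'^{*} \to L^{*} \to \mathrm{Ext}^{2}(N,A) \to 0.\]
So $L'^{*}/F^{*}$ is a submodule of $L^{*}$ of colength $\lambda(N)$. The summand
$F^{*}$ of $V'$ maps onto $F^{*} \subseteq L'^{*}$. The image of
$(v,f,\varphi) \in V'$ in $L^{*}$ is $(v,\cdot)+\xi(f)$, so the image of $V'$ in
$L^{*}$ is the inverse image of $N$. Its colength is
$\lambda\big(E(V,L)\big)-\lambda(N)=\lambda(N)$. The two colengths agree, and the
surjectivity follows.
\end{proof}

\section{The Kernel in Dimension 2 \label{Kernel}}

We must now find out how $e(V,L)$ depends on $L$. If $f$ and $g$ in Lemma
\ref{factor} are coprime, then $Aw$ is a generic Lagrangian of
$M_{\alpha,\beta}$, and Lemma \ref{coker} gives
\begin{equation}
E(M_{\alpha,\beta},Aw) \cong A/(f,g). \label{cyclic}
\end{equation}
In particular, let $\delta\in\m$ be a divisor of 2 and let $g\in\m$ be prime to
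$\delta$. Taking $f=\delta$, $f'=0$, and $g'=\frac{2}{\delta}$ yields the
\emph{metabolic} lattice $M_{0,2g/\delta}$, with a generic Lagrangian whose
linking module is $A/(\delta,g)$. Any two structures of a linking module on a
cyclic module differ by a unit of $A$, so the following definition involves no
choices.

\begin{defn}
Let $J$ be the ideal of $W(k)$ generated by the classes
$e\big(A/(\delta,g)\big)$, where $\delta\in\m$ divides 2 and $g\in\m$ is prime to
$\delta$.
\end{defn}

Every bilinear space over $k$ lifts to a lattice over $A$. Hence, by part $(ii)$
of Lemma \ref{devis}, every element of $J$ equals $e(V,L)$ for a generic
Lagrangian $L$ of a metabolic lattice $V$. We show that this is the only
ambiguity, starting with rank 2. Recall that $2=0$ in $W(k)$.

\begin{lem}
If $\Lambda$ and $\Lambda'$ are distinct generic Lagrangians of a lattice $V$ of
rank 2, then $e(V,\Lambda)+e(V,\Lambda') \in J$. \label{twolines}
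\end{lem}

\begin{proof}
Write $\Lambda=Aw$ and $\Lambda'=Aw'$, and put $\delta=(w,w')\neq0$. If $\delta$
is a unit then $V=\Lambda\oplus\Lambda'$ and both linking modules vanish, so
assume $\delta\in\m$. Let $\p$ be a prime of height 1 containing $\delta$. Over
$A_{\p}$ the vectors $w$ and $w'$ are primitive. If $v \in V_{\p}$ satisfies
$(w,v)=1$ then $w$ and $v$ form a basis, and $w'=\gamma_{\p}w+\delta v$ with
$\gamma_{\p}$ a unit. Taking norms gives $2\gamma_{\p}=-\delta v^{2}$. As this
holds for every such $\p$, we find that $\delta$ divides 2 in $A$. The elements
$\gamma_{\p}$ define a unit $\gamma$ in the total ring of fractions $Q$ of
$A/\delta$, and $w'=\gamma w$ in $V \otimes Q$.

The ring $Q$ is the ring of functions on the punctured spectrum of $A/\delta$. So
each $t \in Q$ is represented by elements $t_{x} \in A_{x}$ and $t_{y} \in A_{y}$
which are congruent modulo $\delta A_{xy}$. Put
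$\iota(t)=\frac{t_{y}-t_{x}}{\delta} \in H$. This defines a linear map $\iota:Q
\to H$, whose kernel is $A/\delta$ since $A_{x} \cap A_{y}=A$.

Let $\xi\in\Lambda^{*}$ take $w$ to 1. The elements $t_{x}=(\xi_{x},w')$ and
$t_{y}=(\xi_{y},w')$ represent $\gamma$, and we have
$\xi_{x}=\frac{t_{x}w+w'}{\delta}$ and $\xi_{y}=\frac{t_{y}w+w'}{\delta}$. Since
$\frac{2t_{x}}{\delta} \in A_{x}$, we get
\[\langle\xi,\xi\rangle=\frac{t_{x}+t_{y}}{\delta}=\iota(\gamma)\quad\text{in }H.\]
Thus $E(V,\Lambda)$ is the quotient of $A$ by the radical of the pairing
$\iota(\gamma ss')$. By symmetry, $E(V,\Lambda')$ arises in the same way from
$\iota(\gamma^{-1}ss')$.

Write $\gamma=\frac{h'}{h}$ with $h$ and $h'$ in $\m$ and prime to $\delta$. The
pairing $\iota\big(\frac{ss'}{hh'}\big)$ makes $X=A/(\delta,hh')$ a linking
module; it is skew-symmetric because 2 kills $X$. The map $A \oplus A \to X$
taking $(s,t)$ to $h's+ht$ pulls this pairing back to the orthogonal sum of the
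two pairings above. Its image $S=h'X+hX$ satisfies $S^{\perp} \subseteq
(hX)^{\perp}=h'X \subseteq S$. Part $(iii)$ of Lemma \ref{devis} now gives
$e(V,\Lambda)+e(V,\Lambda')=e(X) \in J$.
\end{proof}

\begin{prop}
If $L$ and $L'$ are generic Lagrangians of a lattice $V$, then $e(V,L) \equiv
e(V,L')$ modulo $J$. \label{indep}
\end{prop}

\begin{proof}
By Witt's theorem and the Cartan--Dieudonn\'{e} theorem, a product of reflections
of $V\otimes\mathbb{K}$ takes $L\otimes\mathbb{K}$ to $L'\otimes\mathbb{K}$. A
reflection fixes a hyperplane, so we may assume that $L_{0}=L \cap L'$ has corank
1 in $L$ and in $L'$. The rank 2 module $L_{0}^{\perp}/L_{0}$ is torsion-free,
and its bilinear form is unimodular at every prime other than $\m$. Its double
dual $V_{0}$ is therefore a lattice, in which it has finite colength. The modules
$L/L_{0}$ and $L'/L_{0}$ have finite colength in two distinct generic Lagrangians
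$\Lambda$ and $\Lambda'$ of $V_{0}$. We claim that
\begin{equation}
e(V,L)=e(V,L_{0})+e(V_{0},\Lambda). \label{reduce}
\end{equation}
Together with the same formula for $L'$ and Lemma \ref{twolines}, this implies
the proposition.

Identify $\Lambda^{*}=(L/L_{0})^{*}$ with the annihilator of $L_{0}$ in $L^{*}$,
and consider the map $(L_{0}^{\perp})^{*}\oplus\Lambda^{*} \to L^{*}$. It
preserves the pairing on the first summand, as lifts of
$\xi\in(L_{0}^{\perp})^{*}$ are also lifts of $\xi|_{L}$. The lifts of
$\eta\in\Lambda^{*} \subseteq L^{*}$ lie in $(L_{0}^{\perp})_{x}$ and
$(L_{0}^{\perp})_{y}$, and their images are lifts of $\eta$ for $V_{0}$. So the
pairing on the second summand is preserved too. The images of the two summands
are orthogonal, because $(\xi_{x},\eta_{y})=\xi(\eta_{y}) \in A_{y}$.

By part $(iii)$ of Lemma \ref{devis}, it remains to show that any $\xi \in L^{*}$
orthogonal to $\Lambda^{*}$ extends to $L_{0}^{\perp}$. If $\eta$ generates
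$\Lambda^{*}$, then the orthogonality means that $\eta(\xi_{x}-\xi_{y}) \in
A_{x}+A_{y}$. The ideal $\eta(L)$ has finite colength, so $\eta(L_{x})=A_{x}$ and
$\eta(L_{y})=A_{y}$. We can therefore alter the lifts so that
$\eta(\xi_{x}-\xi_{y})=0$, that is, $\xi_{x}-\xi_{y}\in(L_{0})_{xy}$. Then
$\xi_{x}$ and $\xi_{y}$ define the same functional on $L_{0}^{\perp}$. It takes
values in $A_{x} \cap A_{y}=A$ and extends $\xi$, which establishes
\eqref{reduce}.
\end{proof}

We arrive at the description of the kernel.

\begin{thm}
Let $A$ be a regular local ring of dimension 2 and mixed characteristic $(0,2)$.
Then $V \mapsto e(V,L)$ induces an isomorphism of $W(A)$-modules
\[\ker\big(W(A) \to W(\mathbb{K})\big) \cong W(k)/J.\]
If we write $2=xg'+yf'$, then the kernel is generated by the class of the rank 2
lattice $M_{xf',yg'}$. \label{main}
\end{thm}

\begin{proof}
A lattice has its class in the kernel if and only if it has a generic Lagrangian
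$L$. By Proposition \ref{indep}, the image of $e(V,L)$ in $W(k)/J$ depends only
on $V$. It vanishes for metabolic $V$, where we may take $L$ to be a direct
summand. By part $(ii)$ of Lemma \ref{devis} we obtain a $W(A)$-linear map from
the kernel to $W(k)/J$.

By \eqref{cyclic}, the lattice $M_{xf',yg'}$ has a linking module isomorphic to
$k$. Its class has rank 1, so it is a unit in $W(k)$. As $W(A) \to W(k)$ is
surjective, the image of this lattice generates $W(k)/J$. For injectivity, assume
that $e(V,L) \in J$. Adding a metabolic lattice with a suitable generic
Lagrangian makes $e(V,L)=0$, and then Proposition \ref{surgery} applies.
\end{proof}

\begin{cor}
For $A$ as in Theorem \ref{main}, the map $W(A) \to W(\mathbb{K})$ is injective
if and only if $A/(\pi,g)$ has finite odd length for some prime factor $\pi$ of 2
and some $g \in A$. If there is no such pair and $k$ is perfect, then the kernel
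has order 2. \label{criterion}
\end{cor}

\begin{proof}
The ring $W(k)$ has characteristic 2 and is additively generated by classes of
rank 1, whose squares equal 1. So every class of odd rank has square 1. Thus
$J=W(k)$ if and only if one of the generators of $J$ has odd rank, which means
that some $A/(\delta,g)$ has odd length. This length is the sum of the lengths of
the modules $A/(\pi,g)$, over the prime factors $\pi$ of $\delta$ counted with
multiplicity. This gives the criterion. If $k$ is perfect then
$W(k)=\mathbb{Z}/2$.
\end{proof}

For example, injectivity holds whenever some prime factor of 2 lies outside
$\m^{2}$. On the other hand, let
\[A=\mathbb{Z}[x,y]_{(2,x,y)}/(x^{2}+xy+y^{2}-2).\]
Then $A/2$ is a domain, and its normalization is a discrete valuation ring which
is finite over $A/2$ and has residue field $\mathbb{F}_{4}$. All the lengths in
Corollary \ref{criterion} are therefore even. So the kernel has order 2, and it
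is generated by $M_{xy,xy+y^{2}}$. In particular, the failure does not require an
imperfect residue field.

\section{Symbols in Every Residue Characteristic \label{Symbols}}

Over a field, $M_{\alpha,\beta}$ with $\alpha\neq0$ has an orthogonal basis with
norms $\alpha$ and $-\alpha(1-\alpha\beta)$. Hence the alternating sum
\[M_{1,cxy}-M_{x,cy}-M_{y,cx}+M_{xy,c}\]
has the Witt class of the Pfister form attached to the symbol $\{1-cxy,x,y\}$.
For $c=axy$, the last term is the lattice of Theorem \ref{example}. This suggests
that the symbol itself should be defined over $A$ and give a counterexample, and
in this form the construction works for every prime.

For a local ring $A$, the Milnor ring $K_{*}^{M}(A)$ is the tensor algebra of the
group of units modulo the relations $\{t,1-t\}=0$. The map $\dlog$ from
$K_{n}^{M}(A)$ to the module $\Omega_{A}^{n}$ of absolute differential forms takes
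$\{t_{1},\ldots,t_{n}\}$ to
$\frac{dt_{1}}{t_{1}}\wedge\cdots\wedge\frac{dt_{n}}{t_{n}}$. The following lemma
applies the device behind the symbols of \cite{DS} twice.

\begin{lem}
Let $A$ be a local domain, and let $c$, $x$, and $y$ be elements of $\m$ with
$xy\neq0$. Put $u=\frac{1+c}{1+xy}$ and $s=\frac{uy-1}{1-x}$, and define
\[\sigma(c,x,y)=\{1-sx,s,-u\} \in K_{3}^{M}(A).\]
Then the image of $\sigma(c,x,y)$ in $K_{3}^{M}(\mathbb{K})$ is $\{1-cxy,x,y\}$,
and in $\Omega_{A}^{3}$ we have
\[\dlog\sigma(c,x,y)=-\frac{dc \wedge dx \wedge dy}{1-cxy}.\] \label{sigma}
\end{lem}

\begin{proof}
The three entries are units. For any unit $t$, the relations $\{1-txy,txy\}=0$
and $\{x,-x\}=0$ over $\mathbb{K}$ give
\[\{1-txy,x,y\}=-\{1-txy,x,tx\}=-\{1-txy,x,-t\}.\]
This vanishes for $t=-1$. Since $1-cxy=(1+xy)(1-uxy)$, we get
\[\{1-cxy,x,y\}=-\{1-uxy,x,-u\}.\]
Next, $1-uxy=(1-x)(1-sx)$, so that $\{1-uxy,x\}=\{1-sx,x\}=-\{1-sx,s\}$. This
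gives the first assertion.

It suffices to verify the second assertion over the ring obtained from the
polynomial ring $\mathbb{Z}[c,x,y]$ by inverting the polynomials with constant
term 1. There $\Omega^{3}$ is free, so we may compute over the field of
fractions. The formula then follows from the first assertion.
\end{proof}

Fix a prime $p$, and put
\[P(x)=\sum_{i=0}^{p-1}(1-x^{p})^{i}.\]
This is a polynomial in $x^{p}$ with constant term $p$, and
$1-x^{p}P(x)=(1-x^{p})^{p}$. For $p=2$ it equals $2-x^{2}$.

\begin{thm}
Let $n\geq3$, and let
\[A=\mathbb{Z}[a,b_{4},\ldots,b_{n},x,y]_{(p,x,y)}\big/\big(P(x)-ay^{p}\big).\]
Then $A$ is a regular local ring of dimension 2, with an infinite residue field
of characteristic $p$. The symbol
\[\Sigma=\sigma\big(a(xy)^{p-1},x,y\big)\cdot\{b_{4},\ldots,b_{n}\} \in K_{n}^{M}(A)\]
vanishes in $K_{n}^{M}(\mathbb{K})$, but it is non-zero in $K_{n}^{M}(A)/p$. Its
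image in Quillen's group $K_{n}(A)$ is a non-zero element of the kernel of
$K_{n}(A) \to K_{n}(\mathbb{K})$. \label{Milnor}
\end{thm}

\begin{proof}
Regularity follows as in Theorem \ref{example}, and the residue field is
$k=\mathbb{F}_{p}(a,b_{4},\ldots,b_{n})$. For $c=a(xy)^{p-1}$ we have
\[1-cxy=1-x^{p}P(x)=(1-x^{p})^{p}.\]
By Lemma \ref{sigma}, the image of $\sigma(c,x,y)$ over $\mathbb{K}$ is
\[\{(1-x^{p})^{p},x,y\}=\{1-x^{p},x^{p},y\}=0.\]

The ring $A$ maps onto $R=k[x,y]/(x^{p},y^{p})$. As $R$ has characteristic $p$,
the module $\Omega_{R}^{1}$ is free on $da$, the $db_{i}$, $dx$, and $dy$. By
Lemma \ref{sigma}, the image of $\dlog\Sigma$ in $\Omega_{R}^{n}$ is, up to sign,
\begin{equation}
\Big(da\wedge\frac{db_{4}}{b_{4}}\wedge\cdots\wedge\frac{db_{n}}{b_{n}}\Big)
\wedge x^{p-1}dx \wedge y^{p-1}dy. \label{form}
\end{equation}
This is a non-zero element of a group killed by $p$, so $\Sigma$ is not divisible
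by $p$.

For the last assertion we use the Dennis trace $K_{*}(R) \to HH_{*}(R)$. It is a
ring homomorphism, and it takes a unit $t$ to $\frac{dt}{t} \in
\Omega_{R}^{1}=HH_{1}(R)$ (see \cite{L} and Chapter V of \cite{W}). It therefore
takes the image of $\Sigma$ to the class of \eqref{form}, up to sign. The
K\"{u}nneth formula over $\mathbb{F}_{p}$ gives
\[HH_{*}(R)=HH_{*}(k) \otimes HH_{*}\big(\mathbb{F}_{p}[x]/(x^{p})\big) \otimes
HH_{*}\big(\mathbb{F}_{p}[y]/(y^{p})\big),\]
and $HH_{*}(k)=\Omega_{k}^{*}$ by the Hochschild--Kostant--Rosenberg theorem.
Under this decomposition, \eqref{form} is the tensor product of three non-zero
elements. So $\Sigma$ is non-zero in $K_{n}(A)$. Its image in $K_{n}(\mathbb{K})$
factors through $K_{n}^{M}(\mathbb{K})$, hence vanishes.
\end{proof}

The bound $n\geq3$ is optimal, since $K_{2}(A) \to K_{2}(\mathbb{K})$ is
injective for regular local rings of dimension 2 by \cite{vdK}. As with Theorem
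\ref{example}, the proof applies also to the completion of $A$.

\section{Failure of Purity \label{Purity}}

Purity fails one dimension higher. We extend our classes to a ring in which the
previous ring is the divisor $z=0$, and multiply them by $z$. Let
\[B=\mathbb{Z}[a,b,x,y,z]_{(p,x,y,z)}\big/\big(P(x)-ay^{p}-bz^{p}\big).\]
This is a regular local ring with parameters $x$, $y$, and $z$, and with residue
field $k=\mathbb{F}_{p}(a,b)$. Its field of fractions is
$\mathbb{K}=\mathbb{Q}(a,x,y,z)$. The ideal $I=(x^{p},y^{p},z^{p})$ contains $p$,
and $B/I=k[x,y,z]/(x^{p},y^{p},z^{p})$. In particular,
\begin{equation}
(xyz)^{p-1} \notin I. \label{socle}
\end{equation}

\begin{thm}
Put $\sigma=\sigma\big(a(xy)^{p-1},x,y\big) \in K_{3}^{M}(B)$. Then the element
$\sigma\cdot\{z\}$ of $K_{4}^{M}(\mathbb{K})$ has trivial residue at every prime
of height 1 of $B$, but it does not come from $K_{4}^{M}(B)$. \label{pureK}
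\end{thm}

\begin{proof}
At a prime other than $zB$ all the entries of the symbol are units. The residue
at $zB$ is, up to sign, the image of $\sigma$ over the field of fractions of
$B/zB$. It vanishes by the computation in the proof of Theorem \ref{Milnor}.

The space $\Omega_{\mathbb{K}}^{4}$ is spanned by $\omega=da \wedge dx \wedge dy
\wedge dz$. Differentiating the defining relation gives
\[z^{p}db=-y^{p}da+P'(x)dx-pay^{p-1}dy-pbz^{p-1}dz.\]
All the coefficients on the right lie in $I$, since $p$ divides $P'$. Hence the
image of $\Omega_{B}^{4}$ in $\Omega_{\mathbb{K}}^{4}$ is contained in
$z^{-p}I\omega$. But Lemma \ref{sigma} gives
\[\dlog\big(\sigma\cdot\{z\}\big)=-\frac{(xyz)^{p-1}}{1-ax^{p}y^{p}} \cdot z^{-p}\omega,\]
which is not in $z^{-p}I\omega$ by \eqref{socle}.
\end{proof}

For the Witt ring we take $p=2$, so that $2=x^{2}+ay^{2}+bz^{2}$ in $B$.

\begin{thm}
Let $p=2$, and let $M$ be the lattice $M_{axy,xy}$ over $B$. The class of $M(z)$
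in $W(\mathbb{K})$ comes from $W(B_{\p})$ for every prime $\p$ of height 1, but
it does not come from $W(B)$. \label{pureW}
\end{thm}

\begin{proof}
If $\p \neq zB$ then $z$ is a unit at $\p$. Let $\p=zB$. By Lemma \ref{factor},
$M$ is isotropic over the residue field of $\p$. So $M_{\p}$ has a basis $w$,
$w'$ with $w^{2} \in zB_{\p}$ and $(w,w')=1$. In $M(z)$, the vectors
$\frac{w}{z}$ and $w'$ span a lattice $M_{\alpha,\beta}$ over $B_{\p}$, with
$\alpha=\frac{w^{2}}{z}$ and $\beta=zw'^{2}$. This gives the first assertion.

The ring $\overline{B}=B/2B$ is a domain. Its field of fractions is the rational
function field $\kappa=\mathbb{F}_{2}(a,x,y,z)$, in which
$b=\frac{x^{2}+ay^{2}}{z^{2}}$. Suppose that a lattice $V$ over $B$ has the class
of $M(z)$ over $\mathbb{K}$. Injectivity holds for the valuation ring $B_{(2)}$,
in which $z$ is a unit. Hence $V$ and $M(z)$ have the same class over $B_{(2)}$,
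and therefore over $\kappa$. So $\tau\big(M(z)\big) \in T(\kappa)$ lies in the
image of $T(\overline{B})$.

The four partial derivatives of $\kappa$ are linear over the squares, so we may
define $\theta:T(\kappa)\to\kappa$ by
\[\theta(r \otimes s)=z^{2}r\cdot\partial_{a}\partial_{x}\partial_{y}\partial_{z}s.\]
The derivations $\partial_{x}$, $\partial_{y}$, and $\partial_{z}$ kill $a$ and
$b$, hence preserve $\overline{B}$. The derivation $z^{2}\partial_{a}$ takes $a$
to $z^{2}$ and $b$ to $y^{2}$, and kills $x$, $y$, and $z$. Thus $\theta$ maps
the image of $T(\overline{B})$ into the ideal $(y^{2},z^{2})$ of $\overline{B}$.

On the other hand, $\Delta=1+ax^{2}y^{2}$ is killed by $\partial_{x}$,
$\partial_{y}$, and $\partial_{z}$, and
$\partial_{x}\partial_{y}\partial_{z}\big(\frac{xy}{z}\big)=\frac{1}{z^{2}}$.
Equation \eqref{tauM} therefore gives
\[\theta\Big(\tau\big(M(z)\big)\Big)=xyz\Big(a\,\partial_{a}\frac{1}{\Delta}
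+\partial_{a}\frac{a}{\Delta}\Big)=\frac{xyz}{\Delta}.\]
By \eqref{socle} this element is not in $(y^{2},z^{2})$, so no such lattice $V$
exists.
\end{proof}

\end{document}
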